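\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sz}{\mathbf{S}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\Fl}{\mathbb{F}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\restr}{\,\llcorner\,}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{A smooth immersed boundary in Euclidean space with no size-minimizing current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
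\maketitle

\begin{abstract}
The size of a current is its area counted without multiplicity. It is the limit of the size-mass energies of Chambolle, Ferrari and Merlet as the weight of the mass tends to zero. It is an old question whether the size attains its minimum among integral currents with a prescribed smooth boundary. We show that in Euclidean space the answer is negative for immersed boundaries. We construct finitely many $C^\infty$ embedded two-spheres, disjoint except for one common point, whose sum bounds no size-minimizing integral current.\\
For this boundary the integral minimizers of the size-mass energies have unbounded mass. We also obtain embedded boundaries, with parametrizations bounded in every $C^r$ norm, for which size minimizers of bounded mass do not exist.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a compactly supported integral $(k-1)$-cycle in $\R^n$. An integral $k$-current $T$ is given by an oriented rectifiable set $\Sigma$ and a multiplicity $m:\Sigma\to\{1,2,\dots\}$. Its \emph{mass} and its \emph{size} are
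\[
\Ms(T)=\int_\Sigma m\di\Hm^k,\qquad \Sz(T)=\Hm^k(\Sigma).
\]
Between the two lie the energies $\int_\Sigma f(m)\di\Hm^k$ with $f$ subadditive. Working with real multiplicities, Chambolle, Ferrari and Merlet~\cite{CFM} obtain such energies as $\Gamma$-limits of phase field functionals. Their cost $f_a$ controls the mass when $a>0$, and it tends to a constant as $a\downarrow0$. With integer multiplicities, the limit problem is the Plateau problem for the size,
\begin{equation}\label{eq:plateau}
\inf\{\Sz(T)\ :\ T\text{ integral current},\ \de T=\Gamma\},
\end{equation}
which is a classical model for soap films. Coercivity is lost in this limit, and the compactness theorem of Federer and Fleming no longer applies.

Morgan~\cite{Morgan} solved~\eqref{eq:plateau} in codimension one, for smooth $\Gamma$ lying on the boundary of its convex hull. He also observed that the mass may blow up along a minimizing sequence. De Pauw and Hardt~\cite{DPH} studied penalized problems and their limits. Minimizing \emph{sets} exist under homological spanning conditions~\cite{DePauw,Fang}, but this does not provide a current of finite mass. The existence question is stated as open in~\cite{David1,David2,FFL}. We give a counterexample, in the Euclidean metric, in which the boundary is a smooth immersed closed surface with a single multiple point.

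\begin{theorem}\label{teo:main}
Let $n\geq173$. There are finitely many oriented $C^\infty$ embedded two-spheres in $\R^n$, any two of which meet only at the origin, such that their sum $\Gamma$ bounds no integral $3$-current of least size.
\end{theorem}

For this boundary the loss of coercivity does occur, whichever approximation is used. It also affects nearby embedded boundaries.

\begin{theorem}\label{teo:mass}
Let $\Gamma$ be the cycle constructed for Theorem~\ref{teo:main}.
\begin{enumerate}
\item The mass tends to infinity along every minimizing sequence of~\eqref{eq:plateau}. In particular, if $T_a$ minimizes $\Sz+a\Ms$ among integral currents with boundary $\Gamma$, then $\Ms(T_a)\to\infty$ as $a\downarrow0$.
\item There are closed embedded surfaces $\Gamma_\vartheta$, whose parametrizations converge in $C^\infty$ to that of $\Gamma$ as $\vartheta\downarrow0$, with the following property. For every $M$ and all small enough $\vartheta$, the surface $\Gamma_\vartheta$ bounds no size minimizer of mass at most $M$.
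\end{enumerate}
\end{theorem}

Let us describe the mechanism. Near the origin, the sections of $\Gamma$ by parallel hyperplanes are almost straight wires. They lie so close to each other that the sections of a minimizer must follow a given two-dimensional complex. This complex carries two independent integer cycles. Adding them to a minimizer costs no size. For arithmetic reasons it saves none either, with one exception: from time to time a small face disappears if the coefficients of the two cycles satisfy $t'=1-2t$. The cycles take turns, so a minimizer has coefficients $t_{j+1}=1-2t_j$ at scales $(3/4)^j$. Its mass is then infinite.

The main difficulty comes from smoothness, which forces each step to be extremely long compared with its scale. No fixed error per unit length can be afforded, although the minimizer is not known explicitly near the junctions of the complex. We show that it splits exactly into pieces which can be projected to codimension one. There, cycles can be added by relabelling phases.

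Closely spaced boundary curves were used by L.~C.~Young~\cite{Young} to prescribe the shape of a minimizer. The description of hypersurfaces by labelled phases is standard for immiscible fluids~\cite{White0}. Hiding infinitely many features at a point of infinite order flatness is a familiar device for minimal surfaces, see for instance~\cite{Gulliver}.

\medskip
\noindent\textbf{Structure of the paper:} Section~\ref{sec:prel} fixes the notation and states three local results on almost minimal chains, whose proofs are in Appendix~\ref{app}. In Section~\ref{sec:model} we build the cross-section. In Section~\ref{sec:main} we define $\Gamma$ and prove the two theorems. Section~\ref{sec:disc} discusses what remains open.

\section{Preliminaries and notation}\label{sec:prel}

We write $B_r(p)$ for the open ball, $B_r=B_r(0)$, and $\omega_3$ for the volume of the unit ball of $\R^3$.

\subsection{Currents and flat chains}

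We refer to~\cite{Federer,Simon} for currents and varifolds. By a \emph{chain} we mean a compactly supported flat chain with coefficients in $\Z$, where every nonzero integer has norm $1$. The mass for this norm is the size $\Sz$, and $\Fl$ denotes the corresponding flat norm. Since $\Sz\leq\Ms$, an integral current defines a chain with the same boundary, multiplicities and size.

We use the following facts from~\cite{Fleming,White1,White2}.
\begin{itemize}
\item The chains supported in a closed ball form a complete space for $\Fl$, on which $\Sz$ is lower semicontinuous.
\item A $k$-chain of finite size is rectifiable, and its size is the $\Hm^k$ measure of the set where its multiplicity is nonzero. In $\R^k$ it is an integer valued function, which is constant on connected open sets where the boundary vanishes.
\item Restrictions, slices, Lipschitz images and homotopies satisfy the usual estimates. Slices are always taken at generic levels.
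\item A $2$-cycle $Z$ in a closed ball bounds a chain of size at most $C\,\Sz(Z)^{3/2}$ in that ball.
\end{itemize}

\begin{lemma}\label{lem:chains}
Let $\Gamma$ be a smooth immersed closed oriented surface. A solution of~\eqref{eq:plateau} minimizes $\Sz$ among all chains with boundary $\Gamma$.
\end{lemma}
\begin{proof}
Let $T'$ be a chain of finite size with $\de T'=\Gamma$. Write $\Gamma=P_0+\de Q$, where $P_0$ is polyhedral and $Q$ is an integral current of small mass. There are polyhedral chains $P_i\to T'-Q$, in a fixed ball, whose sizes converge to $\Sz(T'-Q)$. By definition of $\Fl$ we have $P_0-\de P_i=A_i+\de A_i'$ with $A_i,A_i'$ polyhedral and of vanishing size. Adding $Q$, $A_i'$ and the cone over $A_i$ to $P_i$, we get an integral current with boundary $\Gamma$ and size at most $\Sz(T')+2\Sz(Q)+o(1)$.
\end{proof}

\subsection{Almost minimal chains}

Let $\beta\geq0$. A $3$-chain $T$ of finite size is \emph{$\beta$-minimal} in an open set if
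\[
\Sz(T)\leq\Sz(T+Z)+\beta\,\Fl(Z)
\]
for every cycle $Z$ supported in that set. Let $\nu(A)=\Sz(T\restr A)$, and let $P$ be the orthogonal projection onto the tangent space of $T$. Pushing $T$ by the flow of a compactly supported field $Y$ which vanishes on $\supp\de T$, we get
\begin{equation}\label{eq:fv}
\Big|\int\operatorname{div}_PY\di\nu\Big|\leq\beta\int|Y|\di\nu .
\end{equation}
By the monotonicity formula~\cite[\S17]{Simon}, it follows that
\begin{equation}\label{eq:density}
\nu(B_r(p))\geq e^{-\beta r}\omega_3r^3\qquad\text{if }p\in\supp T\text{ and }B_r(p)\cap\supp\de T=\varnothing .
\end{equation}
Below, $c_0>0$ is a small dimensional constant.

\begin{proposition}\label{prop:thin}
Let $T$ be $\beta$-minimal in $B_r(p)$ with $\beta r\leq c_0$, and let $S$ be a chain with $\de S=\de T$ in $B_r(p)$. If $\nu(B_r(p))+\Sz(S\restr B_r(p))\leq c_0r^3$, then $\nu(B_{r/2}(p))\leq9\,\Sz(S\restr B_r(p))$.
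\end{proposition}

Points of the ambient space are written $(x,y)$ with $y\in\R$.

\begin{proposition}\label{prop:mean}
Let $T$ be $\beta$-minimal in $B_r(p)$, with $\beta>0$, $\beta r\leq c_0$ and $p\in\supp T$. Let $z(x,y)=\pi x-g(y)$, where $\pi$ is an orthogonal projection, $|g'|\leq1$ and $|g''|\leq\beta$. If $z=0$ on $\supp\de T\cap B_r(p)$, then
\[
|z(p)|\leq\frac{e^{\beta r}}{\omega_3r^3}\int_{B_r(p)}|z|\di\nu+2\beta r^2 .
\]
\end{proposition}

The third result says that a nearly flat minimizer passes exactly through its boundary wires. We use orthonormal coordinates $(s,u,y,z)$, where $s,u,y$ are scalars.

\begin{proposition}\label{prop:attach}
Given $r,\Theta>0$ there is $\eta>0$ with the following property. Let $T$ be $\eta$-minimal in $U=\{|s|,|u|,|y|,|z|<2r\}$, with $\nu(U)\leq\Theta$ and $|z|\leq\eta$ on $\supp T\cap U$. Assume that in $U$:
\begin{enumerate}[(i)]
\item $\de T$ is a finite sum of smooth surfaces in $\{z=0\}$, whose sections $\{y=\mathrm{const}\}$ are lines parallel either to the $s$-axis or to a fixed second direction, at an angle at least $\pi/4$ from it;
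\item the surfaces of the first kind have multiplicities of the same sign, and one of them is $W=\{u=g(y),\,z=0\}$, with $g(0)=0$ and $|g'|,|g''|\leq\eta$.
\end{enumerate}
Then $\supp T\cap U\cap\{s=u=y=0\}\subset\{0\}$.
\end{proposition}

\section{The two-dimensional model}\label{sec:model}

The model depends smoothly and $2$-periodically on a parameter $\tau\in\R$. It involves an integer $L\geq1000$, a large number $D$, and a small number $\eps$ with $1/\eps\in\Z$. They are fixed in Section~\ref{sec:main}.

\subsection{A linear system and its graph}

Consider the following fifteen equations in the integers $\xi_1,\dots,\xi_8,\bar\xi_1,\dots,\bar\xi_8$:
\begin{equation}\label{eq:system}
\begin{gathered}
\xi_i+\bar\xi_i=0\quad(1\leq i\leq8),\qquad \xi_1+\xi_1+\bar\xi_2=0,\qquad \xi_2+\xi_2+\bar\xi_3=0,\\
\xi_4+\xi_4+\bar\xi_5=0,\qquad \xi_4+\xi_5+\bar\xi_6=0,\qquad \xi_7+\xi_7+\bar\xi_8=0,\\
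\xi_3+\bar\xi_7+3=0,\qquad \xi_6+\bar\xi_7+4=0 .
\end{gathered}
\end{equation}
They reduce to $4\xi_1-3\xi_4=1$, so the solutions are
\begin{equation}\label{eq:sol}
(\xi_1,\dots,\xi_8)=(1+3t,\ 2+6t,\ 4+12t,\ 1+4t,\ 2+8t,\ 3+12t,\ 7+12t,\ 14+24t),\qquad t\in\Z .
\end{equation}
The \emph{modulus} of an unknown is $4$ if its index is $4$, $5$ or $6$, and it is $3$ otherwise. No unknown is ever divisible by its modulus.

We take two copies of the system, indexed by $i\in\Z/2\Z$, with parameters $\bt=(t^0,t^1)$. We set
\begin{equation}\label{eq:u}
u^i=\xi^i_8+\xi_7^{i+1}=21+12\,(2t^i+t^{i+1}).
\end{equation}
We say that \emph{relation $i$} holds if $t^{i+1}=1-2t^i$, that is, if $u^i=33$.

We encode these data in an oriented graph. Every edge $e$ has a square $Q_e$, and some vertices have \emph{holes}. Let $Q(c,l)\subset\R^2$ be the square with centre $(c,0)$ and half side $l$.
\begin{itemize}
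\item Each equation gives a vertex with one hole, at position $0$. Each of the two sums $\xi^i_8+\xi_7^{i+1}$ gives a vertex without holes, called \emph{switch $i$}.
\item Each unknown gives a vertex, an auxiliary vertex called its \emph{lid}, and an edge from the lid to the first vertex. The square of this edge is $Q(0,550)$.
\item An unknown occurs at most four times in the equations and switches. Its $q$-th occurrence gives a path of two edges, from its vertex, through a new auxiliary vertex, to the equation or switch. The first edge has square $Q(100q,20)$, and both its endpoints have a hole at position $100q$. The second edge has square $Q(0,l)$, where $l=550,650,750$ for the unknowns of the expression read from right to left.
\end{itemize}
There is one exception. The edge from the lid of $\xi_1^i$, called \emph{balloon $i$}, has square $Q(0,l^i(\tau))$, where $550\leq l^i\leq L$ and, modulo $2$,
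\begin{equation}\label{eq:balloon}
l^i=L\ \text{ on }[i-0.3,\,i+1.3],\qquad l^i=550\ \text{ on }[i+1.4,\,i+1.6].
\end{equation}
The graph is simple and has $2(16+16+37+15)+2=170$ vertices.

Let $\sigma_v\in\{3,4\}$ be the constant term if $v$ is an inhomogeneous equation, and let $\sigma_v=0$ otherwise. A family of integers $(m_e)$ is \emph{balanced} if, for each hole of each vertex $v$,
\begin{equation}\label{eq:balance}
\sigma_v+\sum\pm m_e=0 .
\end{equation}
The sum runs over the edges at $v$ whose square contains the hole, with sign $+$ for incoming edges. The balanced families are exactly the families $m_e(\bt)$ which give to each edge the value of its unknown.

\subsection{The complex}

We work in $\R^{171}$, with an orthonormal basis made of a vector $e_0$ and of the vertices. The coordinates are $h$ and $x_v$. The \emph{plate} of $v$ is $\Pi_v=\operatorname{span}(e_0,v)$, with coordinates $(h,r)$, where $r=x_v-D$. For an edge $e$ between $v$ and $w$ let $V_e=\operatorname{span}(e_0,v,w)$ and
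\[
C_e=\{x\in V_e\ :\ x_v\geq0,\ x_w\geq0,\ (h,\,x_v+x_w-D)\in Q_e\}.
\]
This solid has volume $D\,|Q_e|$. We orient it so that $\de C_e$ is the sum of $Q_e$ in the final plate, $-Q_e$ in the initial plate, and four lateral faces. All the spaces $\Pi_v$ and $V_e$ are linear, so they do not move when the model is dilated.

A \emph{strip} is the region between two parallel lines. A \emph{dense strip} is divided by parallel lines into cells of width at most $\eps$, with successive multiplicities $12,24,36,\dots$ All the lines bounding strips or cells are called \emph{wires}. Let $S_\tau$ be the sum of the following strips.

\smallskip
\emph{Rows and columns.} Fix distinct numbers $\kappa_v$ with $|\kappa_v|(L+10)<1/10$, and put $h_v=h-\kappa_vr$ on $\Pi_v$. In each plate take the strips $\{|r|\leq L+10\}$ and $\{|h_v|\leq L+10\}$. If $v$ has holes, remove $\{|r|<1\}$ from the first, and remove $\{|h_v-c|<1\}$ from the second for each hole position $c$. We identify the hole with $\{|r|<1,\,|h_v-c|<1\}$. If $v$ is a switch, remove $\{|h_v|<50\}$ from the second strip. The remaining components are the rows and the columns. They are dense strips, with wires at the multiples of $\eps$.

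\smallskip
\emph{Side strips.} For each lateral face of $C_e$, take the strip parallel to $v-w$ in its plane which exceeds the face by $1$ on both sides. Rotate it in this plane, about the centre of the face, by a small nonzero angle independent of $\tau$. We choose the angles so that the four directions are distinct, each strip contains its face, and each strip meets the two plates within distance $2$ of $\de Q_e$. These strips are dense.

\smallskip
\emph{Special strips.} If $\sigma_v\neq0$, we add $\{|r|\leq600\}\subset\Pi_v$ with multiplicity $\sigma_v$.

\smallskip
\emph{Switch strips.} Let $0\leq w^i(\tau)\leq\eps/2$ be positive exactly on $(i+0.9,\,i+1.1)$ modulo $2$. Switch $i$ is \emph{open} when $w^i>0$. In its plate we add $\{0<r<w^i\}$ with multiplicity $-33-\mu$, where $\mu\in12\Z$ is the multiplicity of the row cell $\{0<r<\eps\}$.

\smallskip
Let $X_\tau$ be the union of all the strips, with the holes removed. The only part of $X_\tau$ not covered by dense strips consists of the four sets
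\[
G_v=\{|r|<1,\ |h_v|>L+10\}\subset\Pi_v,\qquad\sigma_v\neq0 .
\]
Let $\pi_v$ be the orthogonal projection onto $\Pi_v$. When $\sigma_v\neq0$ and $D$ is large,
\begin{equation}\label{eq:proj}
\pi_v\text{ maps the strips not lying in $\Pi_v$ at distance at least $1$ from }\{|r|\leq2,\ |h|\geq L+5\}.
\end{equation}
Indeed, the side strips adjacent to $v$ project onto nearly radial strips through squares of half side at most $650$. All the others project into the axis $\R e_0$.

Two plates meet only along this axis. For large $D$ their columns cross it in disjoint segments, near $h=-\kappa_vD$. Side strips do not meet the axis.

Let $v$ be an endpoint of $e$. The \emph{ring} of $e$ in $\Pi_v$ is the closed region between the two squares, in the coordinates $(h_v,r)$, obtained by changing the half side of $Q_e$ by $\pm5$. For a balloon we use the half sides $545$ and $L+5$. Rings are disjoint and are bounded by wires. The components of a plate minus its rings are called \emph{panels}. The \emph{block} $X^e\subset V_e$ is the union of the two rings and the four side strips of $e$. Blocks are disjoint, and they meet the closures of panels only along the boundaries of rings.

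A block carries no nonzero compact $2$-cycle. Such a cycle vanishes on both halves of each ring, since they have free edges. Each side strip meets the other three in two bounded parallel segments, which enclose no region, so the cycle vanishes there too. Hence
\begin{equation}\label{eq:conn}
V_e\setminus X^e\quad\text{is connected.}
\end{equation}

\subsection{Multiplicities}

By~\eqref{eq:balance}, the chain $S_\tau+\sum m_e\de C_e$ vanishes on the holes if and only if $(m_e)$ is balanced. We set
\[
S_\tau(\bt)=S_\tau+\sum_em_e(\bt)\,\de C_e .
\]
This chain is carried by $X_\tau$ and has boundary $\de S_\tau$.

\begin{lemma}\label{lem:panel}
On the central panel of switch $i$, the multiplicity of $S_\tau(\bt)$ vanishes on a set of area $100\,w^i$ if relation $i$ holds, and of area at most $2\eps w^i$ otherwise. On any other panel, it is either independent of $\bt$, or nonzero almost everywhere for every $\bt$.
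\end{lemma}
\begin{proof}
On another panel, the multiplicity of $\sum m_e(\bt)\de C_e$ is either independent of $\bt$ or is, up to sign, an unknown. In the second case the modulus of this unknown divides the multiplicities of all the strips of the plate. Notice that switch strips have multiplicities divisible by $3$.

On the central panel of switch $i$, off the switch strip, the multiplicity is congruent to $u^i\equiv1$ modulo $4$. On the switch strip it equals $u^i-33$ plus the multiplicity of the columns. The latter is zero exactly on $\{|h_v|<50\}$, and it takes any other value on at most two cells.
\end{proof}

The next lemma describes a block by phases. For an edge $e$ between $v$ and $w$, consider on $V_e$ the step function
\[
\Psi_\bt=m_e(\bt)\ind_{C_e}+\alpha_v(\bt)\ind_{\{x_w<0\}}+\alpha_w(\bt)\ind_{\{x_v<0\}} .
\]
We choose the integers $\alpha_v,\alpha_w$ so that, on $X^e$, the chain $\de\Psi_\bt$ equals $S_\tau(\bt)-S_\tau$, plus $\sigma_v$ on any ring contained in a special strip.

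\begin{lemma}\label{lem:phase}
Given $e$, $\bt$ and $\bt'$, there are $p\in\{3,4\}$ and a map $\chi:\Z/p\Z\to\Z$ such that
\begin{align}
\Psi_{\bt'}-\Psi_\bt&=\chi(\Psi_\bt)&&\text{outside }\{x_v<0,\ x_w<0\},\label{eq:chi}\\
S_\tau(\bt)&\equiv\de\Psi_\bt\pmod p&&\text{on }X^e.\label{eq:cong}
\end{align}
There is one exception. If $e$ is the inner edge at switch $i$ and $u^i(\bt)\neq u^i(\bt')$, then~\eqref{eq:cong} is only claimed off the switch strip.
\end{lemma}
\begin{proof}
There are four regions: the solid, the region around it, and the regions beyond the two plates. One endpoint of $e$ is an auxiliary vertex, and there $\de\Psi_\bt$ vanishes on one half of the ring for every $\bt$. Merging the two regions separated by this half leaves three regions, which are pairwise adjacent. So~\eqref{eq:chi} holds provided that each of the three jumps of $\Psi_\bt$ is either nonzero modulo $p$ or the same for $\bt'$.

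Let $p$ be the modulus of the unknown of $e$. Up to sign, each jump is identically zero, or an unknown of modulus $p$, or $u^i$. The last case occurs only for the inner edge at a switch. Moreover $p$ divides the multiplicity of every strip on $X^e$ which was not included in $\Psi_\bt$. This proves the lemma outside the exceptional case. In that case take $p=4$. The three jumps are $\xi_7^{i+1},\xi_8^i,u^i$, which are congruent to $3,2,1$.
\end{proof}

\section{The three-dimensional problem}\label{sec:main}

\subsection{Setting}

Let $\lambda=3/4$. Let $C_*$ be the sum of the areas $|Q_e|$ over one copy of the graph, when its balloon has half side $550$. We fix $L$, and then an integer $N\geq3$, such that
\begin{equation}\label{eq:LN}
\lambda^9L^2\geq2C_*+2,\qquad(2C_*+8L^2)\lambda^{3N}\leq1 .
\end{equation}
Next we fix the $\kappa_v$, then a large $D$, then the angles of the side strips. The set $X_\tau$ is now determined. The number $\eps$ is chosen afterwards, and a small $\delta_*>0$ is chosen last.

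Put $\tau(y)=-1/y$ for $y<0$. Let $\delta(y)=\delta_*\lambda^{\tau(y)}$ on $(-1/2,0)$, cut off smoothly so as to vanish outside $(-1,0)$. Let $\phi\in C_c^\infty(-1,1)$ be equal to $1$ on $[-1/2,1/2]$. A wire of the model is a line $\{sd+b(\tau):s\in\R\}$, where $d$ is a fixed unit vector and $b\perp d$. We associate with it the surface
\begin{equation}\label{eq:wire}
(s,y)\longmapsto\big(sd+\delta(y)\phi(s)\,b(\tau(y)),\ y\big)\in\R^{172}.
\end{equation}
This map is $C^\infty$, since $\delta$ and its derivatives vanish to infinite order at $0$. It is a small, compactly supported perturbation of a plane. For each direction $d$, complete a large disc of this plane to a smooth embedded sphere. Every wire then gives an embedded sphere through the origin.

Applying~\eqref{eq:wire} to all the lines of all the strips of $S_\tau$, we obtain an integral $3$-current $S$. Its boundary is an integer combination of these spheres. Repeating them according to multiplicity, we write $\de S=\sum_q\Sigma_q$.

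We add a last coordinate and lift $\Sigma_q$ to the graph of $q\psi$ over it, where $\psi(p)=\delta_*e^{-1/|p|^2}$. Let $\Gamma$ be the sum of the lifted spheres. They are embedded in $\R^{173}$, and any two meet only at $0$. The vertical homotopy gives an integral current $K$ with
\[
\Gamma=\de(S+K),\qquad\Sz(K\restr B_r)\leq C\delta_*e^{-1/r^2}.
\]
From now on the added coordinate is counted among the components of $x$.

Projections do not increase the size, so it is enough to treat $n=173$. \emph{We assume that $T$ solves~\eqref{eq:plateau}}, and we shall prove that $\Ms(T)=\infty$.

\subsection{Localization}

Let $j$ be a large integer. Constants do not depend on $j$, and $o(1)$ refers to $j\to\infty$ with everything else fixed. Put
\[
\delta_j=\delta_*\lambda^j,\qquad r_j=(j^2\delta_j)^{-1},\qquad\beta=(j^3\delta_j)^2 .
\]

\noindent\textit{Step 1. (Removing the lift.)} We have $\Sz(T)\leq C\delta_*$ and $\Sz((S+K)\restr B_r)\leq C\delta_*r^2\lambda^{1/r}$. By Lemma~\ref{lem:chains}, and since $\delta_*$ is small, Proposition~\ref{prop:thin} can be iterated at the origin. It gives $\Sz(T\restr B_r)\leq C\lambda^{1/(2r)}$.

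Let $T_0=(T-K)\restr B_\rho$ for a generic $\rho\in(2/j,3/j)$. Its boundary in $B_\rho$ is $\de S$. By minimality of $T$, it minimizes the size for its own boundary up to an error $2\Sz(K\restr B_\rho)\leq Ce^{-j^2/9}$.

We now translate $y=-1/j$ to $0$ and dilate by $1/\delta_j$, keeping the names of all objects. We apply Ekeland's principle~\cite{Ekeland} among the chains with boundary $\de T_0$ in the closed ball. It yields a $\beta$-minimal chain $\tilde T$ with $\de\tilde T=\de T_0$ and
\begin{equation}\label{eq:ekeland}
\Sz(\tilde T)\leq\Sz(T_0)=o(r_j^3),\qquad\Fl(\tilde T-T_0)=o(1),\qquad\Sz(\tilde T)\leq\Sz(\tilde T+Z)+o(1),
\end{equation}
uniformly for all cycles $Z$. Let $\nu$ be the size measure of $\tilde T$.

We work in the \emph{window} $\{j\leq\tau\leq j+N+1\}$, whose length is of order $r_j$, and for $|x|\leq4j^2$. There the section of $S$ at height $y$ is $S_{\tau(y)}$ dilated by the factor $\lambda^{\tau(y)-j}\in[\lambda^{N+1},1]$. All the objects of Section~\ref{sec:model} are from now on dilated in this way. We write $X$, $X^e$ and $S(\bt)$ for the sets and chains that they sweep out. The wires move with speed at most $\sqrt\beta$ and acceleration at most $\beta$.

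\medskip
\noindent\textit{Step 2. (Rough confinement.)} We have $\Sz(S\restr B_r(p))\leq Cr^2$ for $r\leq r_j$, where $C$ depends only on the total width of the strips. We iterate Proposition~\ref{prop:thin} from the radius $r_j$ down to a radius of order $C/c_0$. This gives $C_1$, depending only on $L$, such that in and around the window
\begin{equation}\label{eq:rough}
\nu(B_r(p))\leq C_1r^2\quad(1\leq r\leq r_j/2),\qquad\dist(\cdot,X)\leq C_1\ \text{ on }\supp\tilde T .
\end{equation}
For the second claim, apply the proposition once more in a ball which misses $\supp S$. We take $D$ much larger than $C_1\lambda^{-N-1}$.

\medskip
\noindent\textit{Step 3. (The arms.)} Outside a large ball $\{|x|\leq R_1\}$, a section of $X$ consists of half strips. An \emph{arm} is the family of those with a given plane and a given direction $d$. Distinct arms either diverge or are at a distance comparable to $D$.

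Near an arm, let $z$ be the displacement from its plane. Let $r$ be a large multiple of $C_1$. Proposition~\ref{prop:mean} and~\eqref{eq:rough} give
\[
|z(p)|\leq\tfrac12\sup_{B_r(p)\cap\supp\tilde T}|z|+2\beta r^2\qquad\text{for }p\in\supp\tilde T .
\]
By iteration, and after increasing $R_1$,
\begin{equation}\label{eq:decay}
|z|\leq H(x):=Ce^{-c|x|}+C\beta\qquad\text{on }\supp\tilde T\cap\{R_1\leq|x|\leq2j^2\}.
\end{equation}
We take $C$ so large that $H\geq1$ for $|x|\leq R_1$. None of these constants depends on $\eps$. By the constancy theorem, the part of $\tilde T$ near an arm projects onto the plane of that arm as $S$ does.

We cut each arm at $x\cdot d=R'$, for a suitable $R'\in(j^2,j^2+1)$. Let $\Omega$ be the part of the closed $C_1$-neighbourhood of $X$ on the inner side of the cuts, and let $\Omega_I=\Omega\cap\{y\in I\}$. Projecting each slice onto the plane of its arm sweeps out a chain $\tilde W$, with
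\[
\Sz(\tilde W)\leq Cr_j\,(e^{-cj^2}+\beta)=o(1).
\]
In the window, $\hat T=\tilde T\restr\Omega+\tilde W$ has the same boundary as $S\restr\Omega$. From now on $X$, $S$ and $S(\bt)$ are restricted to $\Omega$. We write $\hat T\restr I$ for the restriction to $\{y\in I\}$ and $\hat T_y$ for a slice.

\subsection{Lower bound}

Let $A(y)$ be the area of the section of $X$. The \emph{excess} of an interval $I$ is
\[
E(I)=\nu(\Omega_I)-\int_IA(y)\di y .
\]
The strips move slowly and $A\leq Cj^2$, so
\begin{equation}\label{eq:ref}
\Sz(S(\bt)\restr I)\leq\int_IA(y)\di y+o(1)|I|\qquad\text{uniformly in }\bt .
\end{equation}

Given a large $R$ and $\eta>0$, we introduce three subsets of $\Omega$. The set $\mathcal A$ consists of the parts $\{x\cdot d>R\}$ near the arms. The set $\mathcal P$ is the union of the four prisms $\Omega\cap\pi_v^{-1}(G_v)\cap\{|x\cdot e_0|<R\}$. Finally $\mathcal N=\mathcal A\cup\mathcal P\cup\{\dist(\cdot,X)<\eta\}$. The four prisms are disjoint, because their vertices are not adjacent and $D$ is large. On the prism of $v$, let $J$ be the Jacobian of $(x,y)\mapsto(\pi_vx,y)$ along $\tilde T$.

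\begin{lemma}\label{lem:lower}
Given $R$, $\eta$ and $\gamma>0$, if $\eps$ is small enough and $j$ is large, then for every interval $I$
\[
\nu(\Omega_I\setminus\mathcal N)+\int_{\Omega_I\cap\mathcal P}(1-J)\di\nu\leq E(I)+\gamma|I| .
\]
\end{lemma}
\begin{proof}
We bound the sections from below on disjoint sets, and then integrate in $y$. In $\mathcal A$, the projection of Step~3 shows that the section of $\tilde T$ has at least the area of the section of $X$.

The chains $\hat T_y$ and $S_y$ have the same boundary, hence the same image under $\pi_v$. By~\eqref{eq:proj}, this image has multiplicity $\sigma_v\neq0$ on $G_v$. Thus $\int_{\mathcal P}J\di\nu$ accounts for the area of the sets $G_v$ up to distance $R$.

The rest of the section of $X$ is covered by dense strips. Up to an area $\gamma/2$, cover it by disjoint closed parallelograms. We choose each one interior to a dense strip and away from the strips of other planes, with two sides parallel to its wires. In a plate, the other two sides are parallel to the other family of wires. For some $\eta'<\eta$, the normal $\eta'$-neighbourhoods of the parallelograms are disjoint, avoid $\mathcal A\cup\mathcal P$, and contain no wire of another plane. By compactness, the number of parallelograms and $\eta'$ can be chosen independently of $y$ and $\eps$.

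Slice one such neighbourhood across the wires of its dense strip, parallel to the second pair of sides. We get a $1$-chain in a cylinder of radius $\eta'$ around a segment, of length $l$ say. Its boundary consists of points of multiplicity $12$, at distances at most $\eps$, and possibly of the edges of one special or switch strip. The multiplicity of such a strip is not divisible by $12$. So any subsegment which contains a dense wire has nonzero total boundary.

Suppose that $q$ cells contain a set of positive length missed by the projection of the $1$-chain. Choose a generic missed point in each of them. Between two consecutive chosen points, the chain must cross almost every coaxial cylinder of radius less than $\eta'$. Its length is therefore at least
\[
\max\{l-q\eps,\ (q-1)\eta'\}\geq l-\eps-\eps l/\eta' .
\]
For small $\eps$, the coarea formula concludes the proof.
\end{proof}

Let $X^+$ be obtained from $X$ by widening each arm beyond $R_1$ to a single half strip, with a margin $C_1$ in its plane. We say that $\hat T$ is \emph{$\eta$-confined} on an interval if, on that interval,
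\[
\dist(\cdot,X^+)\leq\min\{\eta,H\}\qquad\text{on }\supp\hat T .
\]

\begin{lemma}\label{lem:confine}
For each $\eta>0$ there is $\vartheta(\eta)>0$ such that the following holds for small $\eps$ and large $j$. If $|I|=1$ and $E(I)\leq\vartheta(\eta)$, then $\hat T$ is $\eta$-confined on the concentric interval of length $9/10$.
\end{lemma}
\begin{proof}
We may assume that $\eta$ is small. Choose $R$ so that $H\leq\eta$ for $|x|\geq R/2$. By~\eqref{eq:decay}, only points with $|x|<R/2$ matter. Apply Lemma~\ref{lem:lower} with $\eta/8$ and $\gamma=\vartheta$. Then $\nu(\Omega_I\setminus\mathcal N)\leq2\vartheta$. Moreover $\int_{\Omega_I\cap\mathcal P}|P-P_v|^2\di\nu\leq C\vartheta$, where $P_v$ is the projection onto $\Pi_v\times\R$.

We test~\eqref{eq:fv} with $Y=\varphi_1(x-\pi_vx)\,\varphi_2(h,y)\,\zeta(r)\,v$, where:
\begin{itemize}
\item $\varphi_1\geq0$ vanishes on $B_{\eta/4}$ and equals $1$ outside $B_{\eta/2}$;
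\item $\varphi_2\geq0$ is supported in $\{|h|>L+5,\ |x\cdot e_0|<R,\ y\in I\}$, and equals $1$ outside a thin margin of this set;
\item $\zeta$ is supported in $(-2,2)$, and $\zeta'=1$ on $[-1,1]$.
\end{itemize}
We cut $Y$ off away from $\Omega$. By~\eqref{eq:proj}, its support misses the wires and meets $\mathcal N$ only in $\mathcal P$. On $\mathcal P$ we have $\operatorname{div}_{P_v}Y\geq\varphi_1\varphi_2$. Hence $\int_{\mathcal P}\varphi_1\varphi_2\di\nu\leq C(\sqrt\vartheta+\beta)$.

So the points in question at distance at least $\eta/2$ from $X$ have measure at most $C(\sqrt\vartheta+\beta)$. For small $\vartheta$, by~\eqref{eq:density}, no point of the support is at distance $\eta$ or more.
\end{proof}

\begin{lemma}\label{lem:calm}
For each $\vartheta>0$ there is $\Lambda$, independent of $\eps$, such that for large $j$ every interval of length $\Lambda$ in the window contains a unit interval of excess at most $\vartheta$.
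\end{lemma}
\begin{proof}
Every unit interval contains a $y$ for which $\hat T_y-S(0)_y$ bounds a chain of bounded size. To see this, push the arms into their planes beyond $R_1$, with a cut-off. By~\eqref{eq:rough} and~\eqref{eq:decay}, this has bounded cost on average. What remains is a cycle of bounded size in a bounded set, and we fill it by a cone.

Between two such levels, replace $\hat T$ by $S(0)$. By~\eqref{eq:ekeland} and~\eqref{eq:ref}, the excess between them is at most $C+o(1)$ as long as their distance is bounded. The measure of a unit slab exceeds $\int A$ by at most a constant, by the same comparison and the lower bound in the arms. The lemma follows because $E$ is additive.
\end{proof}

\subsection{Change of parameter}

The following proposition is the core of the proof. Its error term does not depend on the length of the interval. For $\bt\in\Z^2$ and an interval $I$, let
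\[
g(\bt,I)=50\sum_i\int_I\lambda^{2(\tau-j)}\,w^i(\tau)\di y,
\]
where the sum runs over the relations $i$ which $\bt$ violates.

\begin{proposition}\label{prop:change}
There is $\eta_1>0$, and for each $\omega>0$ there is $\eta_2\in(0,\eta_1)$, both independent of $\eps$, such that the following holds for large $j$.
\begin{enumerate}
\item If $\hat T$ is $\eta_1$-confined within distance $1/4$ of an interval $I$, there is a unique $\bt$ such that, over $I$, the part of $\hat T$ near each panel projects onto that panel as $S(\bt)$. We call $\bt$ the \emph{parameter} of $\hat T$.
\item Suppose that $\hat T$ is $\eta_2$-confined on an interval of length $9/10$. Then, within distance $1/10$ of its centre, there is a level $y$ such that $\hat T_y-S(\bt)_y$ bounds a chain of size at most $\omega$. We call the levels so obtained \emph{cut levels}.
\item Suppose that the endpoints of the interval $I$ in 1 are cut levels. Let $\bt'$ satisfy the relation of every switch which opens in $I$. Then there is a chain with the same boundary as $S(\bt')\restr I$ and with size at most
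\[
\Sz(\hat T\restr I)+2\omega-g(\bt,I).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1. (Exact splitting.)} Consider a point of the boundary of a ring. All the wires close to it lie in the plate, and those parallel to the given side have multiplicity $12$. We apply Proposition~\ref{prop:attach} with $r=\lambda^{N+1}/4$ and with $\Theta$ given by~\eqref{eq:rough}. For small $\eta_1$, a point of $\supp\hat T$ which is near $\Pi_v$ and projects onto the boundary of a ring lies on that boundary.

Cutting along these boundaries splits $\hat T$ into one piece for each panel and one for each block. The sizes of the pieces add up, and the new boundaries lie on wires. Project each piece orthogonally onto $\Pi_v\times\R$ or $V_e\times\R$. This fixes its boundary and does not increase its size. Let $T_e$ be the projected piece of the block $e$.

\medskip
\textit{Step 2. (The parameter.)} By the constancy theorem, the projected piece of a panel is $S$ plus an integer constant. The constant is $0$ on unbounded panels. Therefore the boundary of a section of $T_e-S\restr X^e$ is a combination of the four curves which bound the two rings.

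The line through the centres of the two squares of $C_e$ misses this section, and it links each of the four curves once. The total linking number vanishes. So the jumps of the constants across the two rings are $m_e$ and $-m_e$, for some integer $m_e$. By confinement, the projected pieces vanish at the centres of the holes. Hence $(m_e)$ is balanced, which proves 1.

\medskip
\textit{Step 3. (The phase function.)} The chain $T_e-S(\bt)\restr X^e$ has no boundary over $I$, and it has codimension one in $V_e\times\R$. Hence
\begin{equation}\label{eq:f}
T_e=S(\bt)\restr X^e+\de f
\end{equation}
for an integer valued function $f$ of bounded support. This function is locally constant outside $\supp T_e\cup X^e$.

The widened block is a polyhedron whose combinatorial type does not depend on $y$, and its complement is connected by~\eqref{eq:conn}. So, where $\hat T$ is $\eta$-confined, $f$ vanishes at distance more than $C\min\{\eta,H\}$ from it.

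Let $Y$ be the union of the two plates of $e$ minus its two rings. Then
\begin{equation}\label{eq:fzero}
f=0\quad\text{in a neighbourhood of $Y$, and on }\{x_v<0,\ x_w<0\}.
\end{equation}
Indeed, by Step~1, the points near a plate which project outside the ring avoid $\supp T_e\cup X^e$. They can be moved away from the block within that set.

Suppose now that $\hat T$ is $\eta_2$-confined. The sections of $\{f\neq0\}$ then have volume at most
\[
C\int_0^{2j^2}\min\{\eta_2,\ Ce^{-cs}+C\beta\}\di s .
\]
This is as small as we wish when $\eta_2$ is small and $j$ is large. By~\eqref{eq:rough}, the same quantity bounds, on average in $y$ and up to $o(1)$, the size swept out by the slices of the pieces during their projection. These homotopies and the sections of the functions $f$ fill $\hat T_y-S(\bt)_y$. This proves 2. We also require that, at a cut level, the sections of the sets $\{f\neq0\}$ have total volume at most $\omega$.

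\medskip
\textit{Step 4. (Relabelling.)} Let $p$ and $\chi$ be given by Lemma~\ref{lem:phase}. Set
\[
f'=f+\chi(\Psi_\bt+f)-\chi(\Psi_\bt),\qquad T_e'=(S(\bt')\restr X^e)\restr I+\de(f'\ind_I).
\]
Since $f'=0$ wherever $f=0$, the parts of all the $T_e'$ in the two end sections have total size at most $2\omega$.

Over the interior of $I$, by~\eqref{eq:fzero}, $T'_e$ vanishes near $Y$ and in the quadrant $\{x_v<0,\,x_w<0\}$. Elsewhere, \eqref{eq:chi}, \eqref{eq:cong} and~\eqref{eq:f} give
\[
T_e'=T_e+\de\big(\chi(\Psi_\bt+f)\big),\qquad\de(\Psi_\bt+f)\equiv T_e\pmod p .
\]
The second identity shows that the residue classes of $\Psi_\bt+f$ form a partition of finite perimeter, whose interfaces lie in the rectifiable set which carries $T_e$. Any function of the residue jumps only on that set. By the first identity, the size of $T'_e$ over the interior of $I$ is therefore at most that of $T_e$.

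In the exceptional case of Lemma~\ref{lem:phase}, the interfaces may also lie on the part of the switch strip inside the ring. In the model this part has area $20\,w^i$.

\medskip
\textit{Step 5. (Conclusion.)} We add the chains $T'_e$ and the restrictions of $S(\bt')\restr I$ to the panels. The sum has the required boundary. By Lemma~\ref{lem:panel}, only the central panels of open switches can change size.

Suppose that switch $i$ opens in $I$. If $\bt$ satisfies relation $i$, then $u^i(\bt)=u^i(\bt')$, so the panel is unchanged and the exceptional case does not occur. Otherwise the panel saves an area at least $(100-2\eps)w^i$ in the model, while the ring costs at most $20\,w^i$. This proves 3.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Let $\vartheta_1=\vartheta(\eta_1)$ be given by Lemma~\ref{lem:confine}. Choose $\omega\leq\vartheta_1/16$ with $(2N+4)\omega\leq1$, and take the corresponding $\eta_2$.

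\medskip
\textit{Step 1. (Good and bad intervals.)} By Lemmas~\ref{lem:confine} and~\ref{lem:calm}, there are cut levels $y_0<\dots<y_M$ with gaps between $1$ and some $\Lambda'$ independent of $\eps$, such that
\[
\tau(y_0)=j+0.2+o(1),\qquad\tau(y_M)=j+N+0.2+o(1).
\]
An interval between two consecutive levels is \emph{bad} if its excess is at least $\vartheta_1/2$, and \emph{good} otherwise.

We take $\eps$ so small that Lemma~\ref{lem:lower} holds with $\gamma\Lambda'\leq\min\{1,\vartheta_1/2\}$. Then each unit subinterval of a good interval has excess at most $\vartheta_1$. So $\hat T$ is $\eta_1$-confined within distance $1/4$ of every good interval. Its parameter is defined at every $y_q$, and it can change only across a bad interval.

\medskip
\textit{Step 2. (A competitor.)} We define a piecewise constant function $\bt'(y)$. It starts from the parameter of $\hat T$ at $y_0$. For $i=j,\dots,j+N-1$, at a cut level where $\tau=i+0.5+o(1)$, we replace the component $i+1$ by $1-2(t')^i$. Then $\bt'$ satisfies the relation of each switch whenever that switch is open.

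On bad intervals we replace $\hat T$ by $S(\bt')$. On each maximal run of good intervals on which $\bt'$ is constant, we use the chain of Proposition~\ref{prop:change}. If there are $B$ bad intervals, there are at most $B+N+1$ such runs.

Where $\bt'$ jumps, we restore the boundary by adding a combination of the solids $C_e$ in that section. Only one copy of the graph is involved, and by~\eqref{eq:balloon} its balloon has half side $550$. These corrections cost at most $\sum_{q\geq0}\lambda^{3q}C_*D\leq2C_*D$.

At $y_M$ we return in the same way to the parameter of $\hat T$. By~\eqref{eq:LN} this costs at most $D$. Finally we glue to $\hat T$ at $y_0$ and $y_M$, at a cost $2\omega$.

We insert this modification in $\tilde T$. Using~\eqref{eq:ekeland}, \eqref{eq:ref} and $\Sz(\tilde W)=o(1)$, we obtain
\[
\sum_{I\text{ bad}}\big(E(I)-o(1)\big)+\sum_{I\text{ run}}g(\bt,I)\leq(2C_*+1)D+2\omega(B+N+2)+o(1).
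\]
By the choice of $\omega$, for large $j$,
\begin{equation}\label{eq:key}
\frac12\sum_{I\text{ bad}}E(I)+\sum_{I\text{ run}}g(\bt,I)\leq(2C_*+2)D .
\end{equation}
In particular $B$ is bounded independently of $j$.

\medskip
\textit{Step 3. (A large balloon freezes its parameter.)} Suppose that $t^i$ changes across a bad interval $I$ on which $\tau\leq j+3$ and $l^i=L$. Let $b$ be the balloon edge of copy $i$, and let $\bt_\pm$ be the parameters at the ends of $I$. Then $m_b(\bt_+)\neq m_b(\bt_-)$.

The chain $(\hat T-S(\bt_-))\restr I$ becomes a cycle after adding two chains of size at most $\omega$, and the solids $C_e$ of the final section with multiplicities $\pm(m_e(\bt_+)-m_e(\bt_-))$. The projection of this cycle onto the three-dimensional space $V_b$ is zero. The solids other than $C_b$ project onto null sets, and $S(\bt_-)\restr I$ projects onto a set of volume $o(1)$. Hence the projection of $\hat T\restr I$ covers $C_b$ up to a volume $2\omega+o(1)$.

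The set $\mathcal A$ projects far from $C_b$. The set $\mathcal P$ projects within distance $C_1$ of the axis, so it also misses $C_b$. Taking $\eta$ small in the definition of $\mathcal N$, before $\eps$ is chosen, we ensure that the rest of $\mathcal N$ covers a volume at most $1$ of $C_b$. Lemma~\ref{lem:lower} now gives
\[
E(I)\geq4\lambda^9L^2D-4\geq3\lambda^9L^2D .
\]
This contradicts~\eqref{eq:key} and~\eqref{eq:LN}.

By~\eqref{eq:balloon}, the component $j$ of the parameter thus has a single value $t$ for $\tau\in[j+0.25,\,j+1.25]$. Likewise the component $j+1$ has a single value $\tilde t$ for $\tau\in[j+0.75,\,j+2.25]$. Switch $j$ opens in the common part of these two ranges. If its relation failed, the second sum in~\eqref{eq:key} would be at least $c\,r_j-C$, which tends to infinity. Therefore
\begin{equation}\label{eq:rec}
\tilde t=1-2t .
\end{equation}

\medskip
\textit{Step 4. (Back to $T$.)} We return to the original coordinates and read $t$ directly on $T$. Let $v$ be the lid of $\xi_1^j$. Consider the triples $(\rho,q,y)$ such that $\rho\in(1,2)$, the point $q$ lies in the square $\{|h|,|r|<1\}$ of the undilated plate $\Pi_v$, and $\tau(y)\in(j+0.3,\,j+0.7)$. Let $\theta_j(\rho,q,y)$ be the multiplicity at $(\delta(y)q,y)$ of the projection onto $\Pi_v\times\R$ of
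\[
(T-S)\restr\{|x-\pi_vx|<\rho\,\delta(y)\}.
\]

With $\tilde T$ in place of $T$, this multiplicity equals $-(1+3t)$ outside the bad intervals. These fill a vanishing fraction of the range of $y$. After rescaling, $T-\tilde T$ is locally of the form $A_1+\de A_2$ with $\Sz(A_1)+\Sz(A_2)=o(1)$, by~\eqref{eq:ekeland} and the bound on $K$. Slicing $A_2$ with respect to $\rho$, we see that the two multiplicities differ on a vanishing fraction of the triples.

So, for large $j$, there is an integer $t_j$ such that $\theta_j=-(1+3t_j)$ on more than half of the triples. It depends only on $T$, and $t_j=t$. The same reasoning in the same window gives $t_{j+1}=\tilde t$. By~\eqref{eq:rec},
\[
t_{j+1}-\tfrac13=-2\,\big(t_j-\tfrac13\big)\qquad\text{for all large }j .
\]
As $t_j$ is an integer, $|t_j|\geq c\,2^j$ for large $j$. The multiplicities of $S$ are bounded, so the mass of $T$ in $\{j<\tau<j+1\}$ is at least
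\[
c\,|t_j|\,\delta_j^2\,j^{-2}\geq c'\,(9/8)^j\,j^{-2}.
\]
Hence $\Ms(T)=\infty$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:mass}]
Suppose that a minimizing sequence has a subsequence of bounded mass. After projection onto a large ball, the Federer--Fleming theorem gives a flat limit which is an integral current. The size is lower semicontinuous, so this limit solves~\eqref{eq:plateau}, contrary to Theorem~\ref{teo:main}. For every competitor $T'$ we have $\Sz(T_a)\leq\Sz(T')+a\Ms(T')$, so $(T_a)$ is minimizing as $a\downarrow0$. This proves 1.

For 2, lift $\Sigma_q$ to the graph of $q(\psi+\vartheta)$ instead of $q\psi$. The spheres are now disjoint, and $\Gamma_\vartheta-\Gamma$ bounds an integral current of mass at most $C\vartheta$. Size minimizers for $\Gamma_\vartheta$ of bounded mass, along a sequence $\vartheta\downarrow0$, would thus give a minimizing sequence for $\Gamma$ of bounded mass. This contradicts 1.
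\end{proof}

\section{Discussion about the results}\label{sec:disc}

Theorem~\ref{teo:main} shows that smoothness of the parametrization of $\Gamma$ does not ensure that~\eqref{eq:plateau} has a solution, even in flat space. We have not tried to lower the ambient dimension, which is large only because each vertex has its own coordinate.

Two questions are not settled here. The first concerns smooth \emph{embedded} boundaries. Our example has a multiple point, and the proof needs many sheets of $\Gamma$ near it. Theorem~\ref{teo:mass} shows that an existence proof for embedded boundaries cannot rest on a mass bound in terms of the area of $\Gamma$, its curvature and the derivatives of its curvature.

The second concerns real multiplicities, which are those of~\cite{CFM}. With real $t$, one can cancel a face by choosing, for example, $t=-1/3$ in~\eqref{eq:sol}. Lemmas~\ref{lem:panel} and~\ref{lem:phase} then fail, and our construction gives no information.

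\appendix
\section{Local estimates for almost minimal chains}\label{app}

\subsection{Proof of Proposition~\ref{prop:thin}}

Take $p=0$, and let $\mu(\rho)=\Sz((T-S)\restr B_\rho)$ and $\sigma=\Sz(S\restr B_r)$. For almost every $\rho<r$, the boundary of $(T-S)\restr B_\rho$ has size at most $\mu'(\rho)$. It bounds a chain $Q$ in $\overline B_\rho$ with $\Sz(Q)\leq C\mu'(\rho)^{3/2}$.

Compare $T$ with $T-(T-S)\restr B_\rho+Q$, and estimate the flat distance by a cone. This gives
\[
\nu(B_\rho)\leq\sigma+\Sz(Q)+\beta\rho\,\big(\mu(\rho)+\Sz(Q)\big).
\]
Since $\mu(\rho)\leq\nu(B_\rho)+\sigma$, we deduce that $\mu\leq4\sigma+C(\mu')^{3/2}$. If $\mu(r/2)>8\sigma$, then $(\mu^{1/3})'\geq c$ on $(r/2,r)$, so $\mu(r)\geq(cr/2)^3$. This is excluded when $c_0$ is small. Hence $\nu(B_{r/2})\leq9\sigma$.\qed

\subsection{Proof of Proposition~\ref{prop:mean}}

Let $F=|z|+\beta(|\cdot-p|^2-2r^2)$. In $B_r(p)$ it is negative near $\{z=0\}$, hence near $\supp\de T$. Where $z\neq0$ we have $|\nabla F|\leq2$, and $\tr_P\nabla^2F\geq-\beta+6\beta$ for every $3$-plane $P$. By~\eqref{eq:fv}, the function $F_+$ is weakly subharmonic for $\nu$.

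Testing this property with $(\rho^2-|q-p|^2)_+$ gives $\int_{B_\rho(p)}(q-p)\cdot P\nabla F_+\di\nu(q)\geq0$. The monotonicity identity weighted by $F_+$, see~\cite[\S17]{Simon}, uses only fields which vanish near $\supp\de T$. It shows that
\[
\rho\longmapsto e^{\beta\rho}\rho^{-3}\int_{B_\rho(p)}F_+\di\nu
\]
is nondecreasing. We conclude by~\eqref{eq:density}, since $F_+\leq|z|$ and $F(p)=|z(p)|-2\beta r^2$.\qed

\subsection{Proof of Proposition~\ref{prop:attach}}

Suppose that $\supp T\cap U$ contains a point with $s=u=y=0$ and $z\neq0$. Let $K$ be a large dimensional constant and put $c=K^{-2}$. The number $\eta$ is small in terms of $K$, $r$ and $\Theta$.

\medskip
\textit{Step 1. (A highest point above the wire.)} Put $\bar u=u-g(y)$, and consider on $\{|s|,|\bar u|,|y|\leq r\}$ the function
\[
F=|z|-c\,\psi,\qquad\psi=|\bar u|-\frac{\bar u^2}{2r}+\frac{s^2+y^2}{100\,r}.
\]
Its maximum on $\supp T$ is positive. It is attained at a point $p$ where $c\psi\leq\eta$, so $p$ is close to the origin.

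We claim that $\bar u(p)=0$. If not, $F$ is smooth near $p$. Let $P$ be a $3$-plane orthogonal to $\nabla F(p)$. The projection of $z/|z|$ onto $P$ has norm at most $2c$. The directions $s$ and $y$ contribute at most $2$ to the trace of $P$. So the direction $u$, together with the directions of the $z$-space orthogonal to $z$, contributes at least $1-4c^2$. In these directions the Hessian of $F$ is at least $c/r$, up to errors which vanish with $\eta$. In the directions $s$ and $y$ it is $-c/(50r)$. Hence $\tr_P\nabla^2F>c/(2r)$.

By compactness, $\tr_P\nabla^2F\geq c/(4r)-C'|P\nabla F|^2$ near $p$ for all $P$. After subtracting $|\cdot-p|^4$ from $F$, the maximum is strict. The field $(F-F(p)+\vartheta)_+\nabla F$ then violates~\eqref{eq:fv} for small $\vartheta$. This proves the claim.

Put $h=|z(p)|\in(0,\eta]$ and $\rho=Kh$. In the rest of the proof, balls are centred at $p$. Since $\psi$ is $2$-Lipschitz,
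\begin{equation}\label{eq:height}
|z|\leq h+2ct\qquad\text{on }\supp T\cap B_t,\quad t\leq r/2 .
\end{equation}

\medskip
\textit{Step 2. (Area bound.)} Let $\mu(t)=\nu(B_t)$. Project $T\restr B_t$ onto $\{z=0\}$, and add the chain swept out by its slice. For $\rho\leq t\leq r/2$, \eqref{eq:height} gives $|z|\leq3t/K$. This comparison yields
\[
\mu(t)\leq(1+\gamma)\,\omega_3t^3+\gamma\,t\,\mu'(t),\qquad\gamma=C/K .
\]
Integrating the derivative of $t^{-1/\gamma}\mu(t)$, we find
\[
\mu(t)\leq\frac{1+\gamma}{1-3\gamma}\,\omega_3t^3+\Theta\,(2t/r)^{1/\gamma}.
\]
For small $\eta$, it follows that $\mu(t)\leq(1+C/K)\,\omega_3t^3$ for $\rho\leq t\leq2\rho$.

\medskip
\textit{Step 3. (The low part is small.)} On $\supp T\cap B_\rho$ we have $|z|\leq(1+2/K)h$, while $|z(p)|=h$. Proposition~\ref{prop:mean} and Step~2 therefore give
\[
\nu\big(B_\rho\cap\{|z|<h/2\}\big)\leq C\rho^3/K .
\]
Next we test~\eqref{eq:fv} with $\varphi^2z$, where $\varphi$ is a cut-off between $B_\rho$ and $B_{2\rho}$. This gives $\int_{B_\rho}|P\nabla z|^2\di\nu\leq Ch^2\rho$. By the coarea and Cauchy--Schwarz inequalities, there is $a\in(0,h/2)$ such that the slice of $T$ by $\{|z|=a\}$ has size at most $CK^{-1/2}\rho^2$ in $B_\rho$.

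\medskip
\textit{Step 4. (Conclusion.)} Project $T\restr(B_\rho\cap\{|z|<a\})$ onto $\{z=0\}$. We get an integer valued function $\varphi_0$ which vanishes outside a set of volume $C\rho^3/K$. Within distance $\rho/2$ of the projection of $p$, its boundary consists of $\de T$ and of a chain of size at most $CK^{-1/2}\rho^2$.

Consider the segments of half length $\rho/8$, parallel to the second direction, and centred at the points of $W$ within distance $\rho/8$ of the projection of $p$. For large $K$, at least half of them miss this last chain and the wires of the second kind. On such a segment $\varphi_0$ is monotone by (ii), and it jumps at the centre. So it is nonzero on one half of the segment. Thus $\varphi_0\neq0$ on a set of volume at least $c'\rho^3$, with $c'$ independent of $K$. This is a contradiction for large $K$.\qed

\begin{thebibliography}{99}
\bibitem{CFM} A.~Chambolle, L.~Ferrari and B.~Merlet, \emph{Variational approximation of size-mass energies for $k$-dimensional currents}, arXiv:1710.08808.
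\bibitem{David1} G.~David, \emph{Should we solve Plateau's problem again?}, arXiv:1207.4638.
\bibitem{David2} G.~David, \emph{Sliding almost minimal sets and the Plateau problem}, arXiv:1812.02039.
\bibitem{DePauw} T.~De Pauw, \emph{Size minimizing surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{DPH} T.~De Pauw and R.~Hardt, \emph{Size minimization and approximating problems}, Calc. Var. Partial Differential Equations 17 (2003).
\bibitem{Ekeland} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).
\bibitem{Fang} Y.~Fang, \emph{Existence of minimizers for the Reifenberg Plateau problem}, arXiv:1310.4690.
\bibitem{FFL} Y.~Fang, V.~Feuvrier and C.~Liu, \emph{On the equality between the infimum obtained by solving various Plateau's problem}, arXiv:1910.00231.
\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fleming} W.~H.~Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966).
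\bibitem{Gulliver} R.~Gulliver, \emph{A minimal surface with an atypical boundary branch point}, in Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991.
\bibitem{Morgan} F.~Morgan, \emph{Size-minimizing rectifiable currents}, Invent. Math. 96 (1989).
\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{White0} B.~White, \emph{Existence of least-energy configurations of immiscible fluids}, J. Geom. Anal. 6 (1996).
\bibitem{White1} B.~White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999).
\bibitem{White2} B.~White, \emph{Rectifiability of flat chains}, Ann. of Math. 150 (1999).
\bibitem{Young} L.~C.~Young, \emph{Some extremal questions for simplicial complexes V}, Rend. Circ. Mat. Palermo 12 (1963).
\end{thebibliography}
\end{document}
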